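# The moduli space of curves of genus at least 22 is of general type in every characteristic p ≥ 13

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Harris–Mumford extension theorem for pluricanonical forms on $\overline M_g$ in every characteristic $p\ge13$, for all $g\ge7$. It follows that $\overline M_g$ is of general type in these characteristics for all $g\ge22$. We also show that $M_g$ has canonical singularities in every characteristic once $g$ is large. The main tool is a Reid–Tai criterion for wild, possibly non-linear, actions of arbitrary finite groups.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. Write $\overline{\mathcal M}_g$ for the stack of stable curves, $\omega$ for its canonical bundle, and $M_g\subset\overline M_g$ for the coarse spaces.

We do not assume resolution of singularities. For a variety with function field $F$ and dimension $N$, let $P_m$ be the dimension of the space of forms in $(\bigwedge^N\Omega_{F/k})^{\otimes m}$ that are regular at every divisorial valuation of $F$. The variety is *of general type* if $\limsup P_m/m^N>0$. These are the usual notions whenever a smooth proper model exists.

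**Previous results.** In characteristic zero, $\overline M_g$ is of general type for $g\ge24$ by Harris–Mumford, Harris and Eisenbud–Harris [HM, Ha, EH], and for $g=22,23$ by Farkas–Jensen–Payne [FJP]. These results rest on the theorem of [HM] that pluricanonical forms extend over the singularities, which is proved with the Reid–Tai criterion.

If $p>2g+1$, all stabilizers have order prime to $p$ and that argument carries over. For a fixed $p$ this gives general type in only finitely many genera, and in none if $p\le43$. I know of no earlier general type result for $\overline M_g$ outside this tame range. For the related question of uniruledness of $\overline M_{1,n}$ in characteristic $p$, see Sawin [Sa].

The obstacle is that wild quotient singularities need not be log canonical, and cannot be tested on cyclic subgroups [Yam]. Criteria are known for linear actions of cyclic $p$-groups (Yasuda and Tanno; see [Y1, §3]), for linear actions of certain metacyclic groups [TY], and for permutation actions [Y2]. The general question is [Y1, Problem 3.1]. On $\overline{\mathcal M}_g$, the wild stabilizers can be large and non-abelian, and their actions need not be linearizable.

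**New results.**

**Theorem A.** *Let $p\ge13$ and $g\ge7$. Every section of $\omega^{\otimes m}$ on $\overline{\mathcal M}_{g,k}$ is regular at every divisorial valuation, and*
$$P_m(\overline M_{g,k})=h^0(\overline{\mathcal M}_{g,k},\omega^{\otimes m})\ \ge\ P_m(\overline M_{g,\mathbb C})\qquad(m\ge1).$$
*In particular, $\overline M_{g,k}$ is of general type for all $g\ge22$. For these $g$ it is not separably uniruled, and hence not stably rational.*

**Theorem B.** *The variety $M_{g,k}$ has canonical singularities if $p\ge13$ and $g\ge7$. There is an absolute constant $g_0$ such that the same holds for every $p$ when $g\ge g_0$.*

The general type question remains open for $p\le11$.

An element of order $n$ prime to $p$ *satisfies the Reid–Tai inequality* on a representation if, for every primitive $n$-th root of unity $\zeta$, its eigenvalues $\zeta^{r_i}$ with $0\le r_i<n$ have $\sum r_i\ge n$. In §2 we define when a representation of a $p$-group is *large*.

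**Theorem C.** *Let $\mathcal X$ be a smooth, connected, separated Deligne–Mumford stack of finite type over $k$, with trivial generic stabilizer. Suppose that at every geometric point:*

1. *every nontrivial stabilizer element of order prime to $p$ satisfies the Reid–Tai inequality on the cotangent space;*
2. *the cotangent space is large for every $p$-subgroup of the stabilizer.*

*Then the coarse space has canonical singularities.*

**The role of the different.** Kobin and Zureick-Brown [KZB] compute canonical rings of wild stacky curves from the different. A wild point has coefficient at least $1$ in the canonical divisor, and this forces extra sections in low degree. The different also appears twice in our proof. Along a valuation of $\overline M_g$, the different measures how large a pole a form on the stack can acquire (§3). On the wild stacky curves $[X/H]$, where $X$ is a component of a stable curve, the same effect supplies extra quadratic differentials (§4). These are cotangent vectors to $\overline{\mathcal M}_g$, and we show that they compensate for the pole. The use of ramified arcs follows Yasuda's wild McKay correspondence [Y1].

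## 2. Weighted representations

Let $\kappa$ be a field of characteristic $p$ and $P$ a finite $p$-group. A *weighting* of a finite-dimensional $\kappa P$-module $V$ is a decreasing filtration by submodules $V^{\ge a}$, $a\in\mathbb R$, of the following form: there is a basis $e_i$ with real *weights* $a_i$ such that $V^{\ge a}=\langle e_i:a_i\ge a\rangle$. Define $V^{>a}$ similarly. The *mass* is
$$\|V\|=\sum_i|a_i|.$$
Subquotients for any subgroup of $P$ inherit weightings. Mass is additive in short exact sequences.

A *coefficient of price* $c\ge0$ is a function $\sigma\mapsto\xi(\sigma x)$ on $P$, where, for some $a$, we have $x\in V^{\ge a}$ and $\xi\in V^*$ vanishes on $V^{>a+c}$. Let $\mathcal F_c$ be the span of all products of coefficients with total price at most $c$, including the empty product $1$.

For subgroups $H'\le H\le P$, put
$$\gamma(H',H)=\inf\{c:\text{some element of }\mathcal F_c\text{ restricts on }H\text{ to the indicator function of }H'\}.$$
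Only differences of weights are needed as prices, so the infimum is attained when it is finite. It is unchanged by extending $\kappa$.

**Definition.** $V$ is *large* for $P$ if $\gamma(1,P)\le\frac13\|V\|$ for every weighting of $V$.

We use three formal properties.

* The space $\mathcal F_c$ is stable under left and right translation, because the filtration is $P$-stable.
* Multiplying indicator functions gives $\gamma(H'',H)\le\gamma(H'',H')+\gamma(H',H)$ for $H''\le H'\le H$. It also gives $\gamma(H'\cap H'',H)\le\gamma(H',H)+\gamma(H'',H)$ for any $H',H''\le H$.
* A coefficient of an $H$-subquotient of $V$ is the restriction of a coefficient of $V$ of the same price: lift $x$ and extend $\xi$. So $\gamma(H',H)$ can be bounded from above using any $H$-subquotient.

Let $J_d$ denote the $d$-dimensional Jordan block of $\mathbb Z/p$.

**Lemma 2.1.** *Let $H'\le H$ have index $p$. Let $W$ be an $H$-subquotient on which $H'$ acts trivially, with $W\cong\bigoplus J_{d_i}$ and some $d_i>1$. Then*
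$$\gamma(H',H)\sum_i\lfloor d_i^2/4\rfloor\le(p-1)\|W\|.$$

*Proof.* By additivity of mass, it suffices to treat one block $J_d$ with $d>1$. Let $\sigma$ generate $H/H'$, and take a basis $e_i=(\sigma-1)^{i-1}e_1$. The submodules of $J_d$ form a chain, so this basis is adapted to the weighting, with $a_1\le\dots\le a_d$.

The subquotient spanned by $e_i,e_{i+1}$ has the coefficient $\phi(\sigma^j)=j$, of price $a_{i+1}-a_i$. The indicator of $H'$ is $1-\phi^{p-1}$. Hence every gap $a_{i+1}-a_i$ is at least $s=\gamma(H',H)/(p-1)$, and
$$\sum|a_i|\ge\sum_{i\le d/2}(a_{d+1-i}-a_i)\ge\lfloor d^2/4\rfloor s.\qquad\square$$

Put $\epsilon_p=p/\lfloor p^2/4\rfloor$. Then $\epsilon_p\le2$ for all $p$, and $\epsilon_p<1/3$ for $p\ge13$.

**Lemma 2.2.** *Let $W\cong\kappa[\Sigma]$ be an $H$-subquotient that is a permutation module, and let $H'$ be the kernel of the action on $\Sigma$. Then $\gamma(H',H)\le\epsilon_p\|W\|$.*

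*Proof.* By the formal properties, we may assume $\Sigma=H/S$ is transitive. Choose $H=S_0\supset\dots\supset S_l=S$ with successive indices $p$. Let $N_j$ be the kernel of the action of $H$ on $H/S_j$.

The module $\kappa[S_j/S]$ has a flag with trivial one-dimensional quotients. Inducing to $H$, we get a flag of $W$ with $p^{l-j}$ quotients isomorphic to $\kappa[H/S_j]$. One of them has mass at most $p^{j-l}\|W\|$.

The group $N_{j-1}$ preserves each fibre of $H/S_j\to H/S_{j-1}$. It acts on that fibre either trivially or through $\mathbb Z/p$, and in the second case the fibre spans a block $J_p$. Applying Lemma 2.1 to these fibres and adding gives
$$\gamma(N_j,N_{j-1})\le\frac{p-1}{\lfloor p^2/4\rfloor}\,p^{j-l}\|W\|.$$
Sum over $1\le j\le l$. $\square$

## 3. A criterion for wild inertia

Let $\mathcal X$ be a smooth, connected, separated Deligne–Mumford stack of finite type over $k$, with trivial generic stabilizer. Let $F$ be its function field and $N$ its dimension. Let $v$ be a divisorial valuation of $F$ with a centre on the coarse space. Write $O$ for the strict henselization of its valuation ring, $K$ for the fraction field of $O$, and $\pi$ for a uniformizer.

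**The inertia group.** Over the strict henselization of the coarse space at the centre, $\mathcal X$ is $[\operatorname{Spec}R/\Gamma]$. Here $R$ is a strict local ring of $\mathcal X$ and $\Gamma$ is the stabilizer [Ol, Theorem 11.3.1].

The generic point of $\mathcal X$ gives a $\Gamma$-torsor over $K$. A connected component of it is a Galois extension $L/K$ with group $G\le\Gamma$. Since $R$ is integral over $R^\Gamma$, we obtain a $G$-equivariant local homomorphism $R\to O_L$.

Let $w$ be the valuation on $L$ with $w(\pi)=1$. Let $e$ be the ramification index, and $\kappa$ the residue field of $L$. The residue extension is purely inseparable, so $G$ acts trivially on $\kappa$. We have $G=P\rtimes T$, with $P$ a $p$-group and $T$ cyclic of order prime to $p$. For $\sigma\in P$ and $\beta\in L^\times$, the unit $\sigma(\beta)/\beta$ has residue $1$.

**Three lattices.** The modules $\Omega_{O/k}$ and $\Omega_{O_L/k}$ are free of rank $N$. In each, the differential of a uniformizer is part of a basis. Consider the following $G$-stable lattices in $\Omega_{L/k}$:
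$$M=\Omega_{R/k}\otimes_RO_L,\qquad \Lambda=\Big(\Omega_{O/k}+O\frac{d\pi}{\pi}\Big)\otimes_OO_L,\qquad \Lambda_L=\Omega_{O_L/k}+O_L\frac{d\pi_L}{\pi_L}.$$
Both $M$ and $\Lambda$ lie in $\Lambda_L$, and $\Lambda$ has a $G$-invariant basis.

Normalize lengths so that $O_L/(y)$ has length $w(y)$. Let $d$ be the valuation of the different of $L/K$. The extension $O_L/O$ is a finite flat complete intersection, so $\Omega_{O_L/O}$ has length $d$ [Ku, §10]. Thus
$$\delta:=\operatorname{length}(\Lambda_L/\Lambda)=d-1+1/e.$$
By the definition of the different, $w(y)\ge n-d$ implies $\operatorname{Tr}_{L/K}y\in\pi^nO$ for integers $n$. Since $w(y)+\delta\in\frac1e\mathbb Z$, this gives
$$w(\operatorname{Tr}_{L/K}y)\ge\lceil w(y)+\delta\rceil.\tag{1}$$

Choose a basis $f_i$ of $\Lambda$ and elements $\lambda_i\in L^\times$ such that the $\lambda_if_i$ form a basis of $M$. Put
$$a_i=w(\lambda_i),\qquad A(v)=\sum a_i.$$
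An $m$-canonical form on $F$ is regular at $v$ exactly when it lies in $(\pi\det\Lambda)^{\otimes m}$. A section of $\omega_{\mathcal X}^{\otimes m}$ defined near the centre lies in $(\det M)^{\otimes m}$. **Such a section is therefore regular at $v$ whenever $A(v)\ge1$.**

The module $V=M\otimes\kappa$ is the cotangent representation of $G$. Put $\mathfrak m_a=\{y\in L:w(y)\ge a\}$, and let $V^{\ge a}$ be the image of $M\cap\mathfrak m_a\Lambda$. This is a $G$-stable weighting with weights $a_i$.

The negative weights have total absolute value $\operatorname{length}((M+\Lambda)/\Lambda)$, which is at most $\delta$. Hence
$$A(v)\ge\|V\|-2\delta.\tag{2}$$

**Proposition 3.1.** *We have $A(v)\ge1$ in each of the following cases:*

* (a) *$G=1$;*
* (b) *$P=1$, and a generator of $G$ satisfies the Reid–Tai inequality on $V$;*
* (c) *$P\ne1$, and $V\otimes\bar\kappa$ is large for $P$.*

*Proof.* In case (a), $M\subset\Omega_{O/k}$, and the latter has colength $1$ in $\Lambda$.

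In case (b), $\delta=0$, so all $a_i\ge0$. The generator multiplies a suitable uniformizer of $L$ by a primitive $e$-th root of unity $\zeta$. It acts trivially on $\Lambda\otimes\kappa$, so it acts on $V^{\ge a}/V^{>a}$ by $\zeta^{ea}$. The Reid–Tai inequality gives $\sum ea_i\ge e$.

Now consider (c). Put $c=\gamma(1,P)$, so that $\|V\|\ge3c$. We bound $c$ from below.

The indicator of the identity has nonzero sum over $P$. Hence some product of coefficients
$$\phi(\sigma)=\prod_j\xi_j(\sigma x_j)$$
of total price at most $c$ has $\sum_{\sigma\in P}\phi(\sigma)\ne0$. Here $x_j\in V^{\ge\alpha_j}$, $\xi_j$ vanishes on $V^{>\alpha_j+c_j}$, and $\sum c_j\le c$. By multilinearity we may assume that each $x_j$ is a $T$-eigenvector.

Since $|T|$ is prime to $p$, we can lift $x_j$ to a $T$-eigenvector $\tilde x_j\in M\cap\mathfrak m_{\alpha_j}\Lambda$, with character valued in $k^\times$. Lift $\xi_j$ to $\tilde\xi_j:M\to O_L$, choosing the value $0$ on $\lambda_if_i$ whenever $a_i>\alpha_j+c_j$. Its $L$-linear extension maps $\Lambda$ into $\mathfrak m_{-\alpha_j-c_j}$.

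The function $\tilde\phi(\sigma)=\prod_j\tilde\xi_j(\sigma\tilde x_j)$ takes values in $O_L$ and lifts $\phi$. Expand each $\tilde x_j$ in an invariant basis of $\Lambda$, and put $\alpha=\sum\alpha_j$. We obtain
$$\tilde\phi(\sigma)=\sum_lz_l\,\sigma(y_l),\qquad w(y_l)\ge\alpha,\quad w(z_l)\ge-\alpha-c,$$
where all the $y_l$ lie in one $T$-eigenspace $L_\chi\subset L$.

Take any nonzero $\beta\in L_\chi$. Each $y_l/\beta$ is $T$-invariant, so
$$\sum_{\sigma\in P}\tilde\phi(\sigma)\frac{\beta}{\sigma(\beta)}=\frac1{|T|}\sum_lz_l\,\beta\operatorname{Tr}_{L/K}(y_l/\beta).$$
The left side is a unit, since it reduces to $\sum_P\phi$. Put $t=\alpha-w(\beta)+\delta$. Applying (1) to the right side gives $0\ge-\alpha-c+w(\beta)+\lceil t\rceil$, that is,
$$c\ge\delta+\lceil t\rceil-t.\tag{3}$$

Let $e'$ be the ramification index of $L^T/K$. As $\beta$ varies, $t$ runs through a coset of $\frac1{e'}\mathbb Z$.

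If $e'>1$, choose $\beta$ with $\lceil t\rceil-t\ge1/2$. Then (2) and (3) give $A(v)\ge3c-2\delta\ge3/2$.

If $e'=1$, then $e=|T|$, and the different of the tame extension $L/L^T$ has valuation $1-1/e$. So $\delta$ is the valuation of the different of $L^T/K$. This is an integer because $e'=1$. It is positive because $O$ is strictly henselian and $L^T\ne K$. Thus $A(v)\ge3c-2\delta\ge\delta\ge1$. $\square$

**Proof of Theorem C.** By Proposition 3.1, $A(v)\ge1$ for every $v$ centred on the coarse space $Y$. Taking norms of local generators shows that some power $\omega_{\mathcal X}^{\otimes n}$ descends to a line bundle $\mathcal L$ on $Y$. Its local sections are regular at every divisorial valuation centred in their domain. In particular $\mathcal L\subset\mathcal O_Y(nK_Y)$.

Conversely, forms regular in codimension one on $Y$ pull back to regular forms on $\mathcal X$. So $\mathcal L=\mathcal O_Y(nK_Y)$. Thus $nK_Y$ is Cartier and all discrepancies are nonnegative. $\square$

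## 4. Wild group actions on smooth curves

In this section $\kappa$ is algebraically closed. Let $X$ be a smooth projective curve of genus $h\ge2$ over $\kappa$, and let $H\ne1$ be a $p$-group of automorphisms of $X$. Let $D$ be a reduced divisor, possibly zero, fixed pointwise by $H$. Fix an arbitrary weighting of the $H$-module
$$W=H^0(X,\omega_X^{\otimes2}(D)).$$
By Riemann–Roch, any set of at most $2h-3$ points imposes independent conditions on $W$.

**Lemma 4.1.** *If $B\le H$ and $m\ge1$ is an integer with $m|B|\le2h-3$, then $\gamma(1,B)\le\epsilon_p\|W\|/m$.*

*Proof.* Evaluation on $m$ free orbits gives a surjection $W\to\kappa[B]^{\oplus m}$. One of the $m$ resulting subquotients $\kappa[B]$ has mass at most $\|W\|/m$. Apply Lemma 2.2. $\square$

### The quotient stack

Let $h'$ be the genus of $X/H$. As in [KZB], the canonical degree of the wild stacky curve $[X/H]$ is
$$\frac{2h-2}{|H|}=2h'-2+\sum_yc_y,\qquad c_y=\frac1{|I_y|}\sum_{i\ge0}(|I_{y,i}|-1)\ge2-\frac2{|I_y|}.\tag{4}$$
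The sum runs over the branch points. The $I_{y,i}$ are the lower ramification groups of the inertia group $I_y$.

Call the action *one-point* if $h'=0$ and there is exactly one branch point. For any other action, the positive number (4) is at least $2-4/p$ when $p$ is odd. It is at least $1/2$ when $p=2$, since each $c_y$ is then either $1$ or at least $3/2$. Therefore:
$$\text{if the action is not one-point, then }|H|\le4h,\text{ and }|H|\le2h-3\text{ when }p\ge5.\tag{5}$$

Suppose the action is one-point. Its inertia group is all of $H$. Otherwise it would lie in a proper normal subgroup, giving a nontrivial connected étale cover of $\mathbb P^1$. So there is a unique ramified point $\infty\in X$. Write $H=H_0=H_1\supset H_2\supset\cdots$ for its ramification groups. Formula (4) becomes
$$2h=\sum_{i\ge2}(|H_i|-1).\tag{6}$$
Put $Q=H_2$ and $q=|Q|\ge p$. By (6) and Riemann–Hurwitz, $X/B$ has genus zero for every subgroup $B\supset Q$.

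A one-point group can have order comparable to $h^2$. The next lemma reduces us to a subgroup of order at most $4h$. The central extension used in its proof is familiar from [St, LM].

**Lemma 4.2.** *For a one-point action there is a subgroup $Q\le B\le H$, with $[B:Q]=p^l$, such that*
$$2h\ge p^l(q-1),\qquad\gamma(B,H)\le l\,\gamma(1,Q).$$
*If $l=0$, then $H=B=Q$.*

*Proof.* We use the standard properties of ramification groups in [Se, Chapter IV]. Let $r\ge2$ be the largest index with $H_r=Q$. Then $2h\ge(r-1)(q-1)$ by (6).

Choose $H_{r+1}\le S\le Q$ with $[Q:S]=p$. Since $[H,Q]\subset H_{r+1}$, the subgroup $S$ is normal in $H$, and $Z=Q/S$ is central in $\bar H=H/S$. The quotient $\bar H/Z$ is elementary abelian. The formula for ramification in a quotient gives
$$\bar H_1=\bar H,\qquad\bar H_2=\dots=\bar H_r=Z,\qquad\bar H_{r+1}=1.$$

Let $\bar B$ be a maximal abelian subgroup of $\bar H$, and let $B$ be its preimage in $H$. The group $\bar B$ contains $Z$ and is its own centralizer. This proves the last assertion. The Hasse–Arf theorem for $\bar B$ says that $1+(r-1)/p^l$ is an integer. Hence $p^l\le r-1$, which proves the first inequality.

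For the second, we may assume $l\ge1$ and that $c=\gamma(1,Q)$ is finite. Consider the functions
$$\sigma\longmapsto\sum_{z\in Q}\phi(z\sigma),\qquad\phi\in\mathcal F_c.$$
They form a space stable under right translation by $H$. This space is nonzero, since some $\phi$ restricts on $Q$ to the indicator of $1$. As $H$ is a $p$-group, the space contains a nonzero invariant, and hence the constant $1$.

Choose $\phi$ giving this constant, and put $\psi(\sigma)=\sum_{s\in S}\phi(s\sigma)$. Then $\psi\in\mathcal F_c$ descends to $\bar H$ and has sum $1$ on every coset of $Z$.

For $\tau\in\bar H$, the function
$$\sigma\longmapsto1-\sum_{j=0}^{p-1}\psi(\tau^j\sigma\tau^{-j})$$
belongs to $\mathcal F_c$. If $\sigma$ commutes with $\tau$, its value is $1$. Otherwise the conjugates run through $Z\sigma$, and its value is $0$. It is therefore the indicator of the centralizer of $\tau$.

Finally, $\bar B$ is generated by $Z$ and $l$ elements, so it is the intersection of $l$ such centralizers. $\square$

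### Characteristic at least 13

**Proposition 4.3.** *Suppose $p\ge13$, and suppose that $D\ne0$ or $h\ge7$. Then $W$ is large for $H$.*

*Proof.* If $|H|\le2h-3$, apply Lemma 4.1. So assume $|H|\ge2h-2$. By (5) the action is one-point, and $D$ is $0$ or $\infty$.

**Case 1: $H\ne Q$.** Take $B$ from Lemma 4.2, and put $n=p^l\ge p$. Choose $Q\le B'\le B$ with $[B:B']=p$. Then $|B'|=nq/p$ and $2h\ge nq-n$. Since $q\ge p$,
$$(p-2)|B'|\le nq-2n\le2h-3,\qquad(2p-3)|B'|\le2nq-3n\le4h-4.\tag{7}$$

Apply Lemma 4.1 to $B'$ with $m=p-2$, and to $Q$ with $m=(p-2)p^{l-1}$. Using Lemma 4.2 and $l\le p^{l-1}$, we get
$$\gamma(1,B')\le\frac{\|W\|}{3(p-2)},\qquad\gamma(B,H)\le\frac{\|W\|}{3(p-2)}.$$

On $X/B'=\mathbb P^1$, choose a coordinate $x$, with its pole below $\infty$, on which a generator of $B/B'$ acts by $x\mapsto x+1$. The cover is étale away from $\infty$. So on $X$, the form $dx$ has divisor $(2h-2)\infty$, and $x$ has pole order $|B'|$.

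By (7), $W$ contains $x^j(dx)^2$ for $0\le j\le2p-3$. These span $J_p\oplus J_{p-2}$. The first summand comes from the polynomials of degree less than $p$, and the second from the multiples of $x^p-x$. We have $\lfloor p^2/4\rfloor+\lfloor(p-2)^2/4\rfloor=(p-1)^2/2$, so Lemma 2.1 gives $\gamma(B',B)\le2\|W\|/(p-1)$. In total,
$$\gamma(1,H)\le\Big(\frac2{33}+\frac16\Big)\|W\|\le\frac13\|W\|.$$

**Case 2: $H=Q$.** Since $q\ge2h-2$, formula (6) gives $\sum_{i\ge3}(|H_i|-1)\le3$. So $H_3=1$ and $2h=q-1$.

Choose $H'\le H$ of index $p$. The cover $X/H'\to X/H$ is an Artin–Schreier cover of the line with one branch point and ramification jump $2$. After a change of coordinates it is
$$x^p-x=u^2,$$
and a generator of $H/H'$ acts by $(x,u)\mapsto(x+1,u)$.

On $X$, the functions $u$ and $x$ have pole orders $q$ and $2q/p$, and $du$ has divisor $(q-3)\infty$. Thus $u^ix^j(du)^2\in W$ whenever $i,j\ge0$ and
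$$iq+2jq/p\le2q-6+\deg D.\tag{8}$$

*If $q\ge p^2$*, then (8) allows $i=0$ and $j\le p-1$. This gives a block $J_p$, so $\gamma(H',H)\le4\|W\|/(p+1)$. Also $(p-1)|H'|\le q-4=2h-3$, so Lemma 4.1 gives $\gamma(1,H')\le\|W\|/(3(p-1))$. The total is at most $(\frac27+\frac1{36})\|W\|\le\frac13\|W\|$.

*If $q=p\ge17$*, then (8) allows $i=0$ and $j\le p-3$, giving a block $J_{p-2}$. Since $\lfloor(p-2)^2/4\rfloor=(p-1)(p-3)/4\ge3(p-1)$, Lemma 2.1 gives the result.

*If $q=p=13$*, then $h=6$, so $D=\infty$ by hypothesis. Now (8) allows $i=0$ with $j\le10$, and $i=1$ with $j\le4$. This gives $J_{11}\oplus J_5$. Since $30+6=3(p-1)$, Lemma 2.1 again gives the result. $\square$

### All characteristics

**Proposition 4.4.** *There is an absolute constant $h_0$ such that $W$ is large for $H$ whenever $h\ge h_0$.*

*Proof.* Assume $h\ge6$, and put $\eta=32/\log(h/4)$. We first prove
$$\gamma(1,B)\le\eta\|W\|\quad\text{for every }B\le H\text{ with }|B|\le4h.\tag{9}$$

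List the absolute values of the weights as $\theta_1\ge\theta_2\ge\cdots$. Fix an integer $1\le r\le h/4$, and put $\theta=\theta_r$. Then $W^{\ge-\theta}$ has codimension less than $r$, and $W^{>\theta}$ has dimension less than $r$.

Choose $2r$ points in distinct free $H$-orbits. Let $\operatorname{ev}:W\to U$ be evaluation at these points, so that $\dim U=2r$. Let $\Sigma\subset B\smallsetminus\{1\}$ have at most $\lceil h/(4r)\rceil$ elements. Then $2r(|\Sigma|+1)\le3h/2\le2h-3$. So the values $\operatorname{ev}(\sigma f)$ for $\sigma\in\Sigma\cup\{1\}$ can be prescribed independently.

Consider the sections $f\in W^{\ge-\theta}$ with $\operatorname{ev}(\sigma f)=0$ for all $\sigma\in\Sigma$. Their image in $U$ has dimension greater than $r$, so it is not contained in $\operatorname{ev}(W^{>\theta})$. Choose such an $f$, and a functional on $U$ that is $1$ on $\operatorname{ev}(f)$ and $0$ on $\operatorname{ev}(W^{>\theta})$. They give a coefficient of price $2\theta$ that is $1$ at the identity and $0$ on $\Sigma$.

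At most $16r$ such sets $\Sigma$ cover $B\smallsetminus\{1\}$. Hence $\gamma(1,B)\le32r\theta_r$. Dividing by $32r$ and summing over $r\le h/4$ proves (9).

If the action is not one-point, (5) and (9) give $\gamma(1,H)\le\eta\|W\|$.

For a one-point action, take $B$ and $l$ from Lemma 4.2. Then $|B|=p^lq\le4h$, so (9) applies to both $B$ and $Q$. If $l\le8$, we obtain $\gamma(1,H)\le9\eta\|W\|$. If $l\ge9$, then $2^{l-2}q\le h$, so Lemma 4.1 gives $\gamma(1,Q)\le2^{3-l}\|W\|$. Hence
$$\gamma(1,H)\le(\eta+l\,2^{3-l})\|W\|\le\Big(\eta+\frac9{64}\Big)\|W\|.$$
All these bounds are at most $\frac13\|W\|$ once $\eta\le1/27$. $\square$

## 5. Proofs of Theorems A and B

The cotangent space of $\overline{\mathcal M}_g$ at a stable curve $C$ is $V=H^0(C,\Omega_C\otimes\omega_C)$.

**Proposition 5.1.** *Let $C$ be a stable curve of genus $g\ge7$ over an algebraically closed field of characteristic $p\ge13$. Then $V$ is large for every $p$-subgroup $P\le\operatorname{Aut}(C)$.*

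*Proof.* Let $X_i$ be the normalizations of the components of $C$, and let $D_i\subset X_i$ be the preimages of the nodes. Pulling back to the normalization gives the standard exact sequence
$$0\to V_0\to V\to\bigoplus_iW_i\to0,\qquad W_i=H^0(X_i,\omega_{X_i}^{\otimes2}(D_i)).$$
Here $V_0$ is a direct sum of one line for each node. A $p$-group has no nontrivial characters in characteristic $p$, so $V_0$ is the permutation module on the nodes.

Fix a weighting of $V$. Let $P_0$ be the kernel of the action of $P$ on the nodes. Lemma 2.2 gives $\gamma(P_0,P)\le\frac13\|V_0\|$.

Since $p$ is odd, $P_0$ fixes every branch at every node. It therefore preserves each $X_i$ and fixes $D_i$ pointwise. Order the components, so that $V_0$ and the $W_i$ are the successive quotients of a $P_0$-stable flag in $V$.

Let $P_i$ be the kernel of the action of $P_0$ on $X_i$. If $P_i\ne P_0$, then $X_i$ has genus at least two. Indeed, a rational component has at least three fixed points, and the automorphism group of a pointed genus one curve has order dividing $24$. Moreover, either $D_i\ne0$, or $X_i=C$ has genus at least seven. Proposition 4.3 therefore gives $\gamma(P_i,P_0)\le\frac13\|W_i\|$.

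The $P_i$ have trivial intersection, so
$$\gamma(1,P)\le\gamma(P_0,P)+\sum_i\gamma(P_i,P_0)\le\tfrac13\|V\|.\qquad\square$$

For tame automorphisms we use the following consequence of [HM, §1, Theorem 2].

> Let $C$ be a complex stable curve of genus $g\ge4$, and let $\tau\ne1$ be an automorphism. Either $\tau$ satisfies the Reid–Tai inequality on $H^0(\Omega_C\otimes\omega_C)$, or $C$ has a tail of arithmetic genus one and $\tau$ is the identity on the rest of $C$. In the second case $\tau$ has order at most $6$.

**Lemma 5.2.** *The same statement holds over an algebraically closed field of characteristic $p$, for automorphisms of order prime to $p$.*

*Proof.* The space of deformations of $C$ over the Witt vectors that preserve all nodes is formally smooth. The action of $\tau$ on it can be linearized, so its fixed locus is also formally smooth. Hence $(C,\tau)$ lifts to characteristic zero with the same dual graph and the same component genera.

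The cotangent space of the moduli stack along this lift is a free module over the Witt vectors. So the eigenvalues in characteristic zero are the Teichmüller lifts of those of $\tau$. Apply the quoted theorem to the geometric generic fibre. $\square$

We handle elliptic tails with the classical test curve, as de Preter does in [dP]. Let $\Delta=\sum\Delta_i$ be the boundary divisor of the stack.

**Lemma 5.3.** *For $g\ge4$, every section of $\omega^{\otimes m}$ vanishes to order at least $9m$ along $\Delta_1$.*

*Proof.* The class of $\omega$ is $13\lambda-2\Delta$ [HM, §2], and this identity specializes to characteristic $p$. Attach a general pencil of plane cubics, at a base point, to a fixed pointed curve of genus $g-1$. On the resulting complete curve, $\lambda$, $\Delta_0$ and $\Delta_1$ have degrees $1$, $12$ and $-1$, and the other $\Delta_i$ have degree zero. So $\omega$ has degree $-9$.

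These curves sweep out a dense subset of $\Delta_1$. A section vanishing to exact order $j$ along $\Delta_1$ therefore gives a nonzero section of a line bundle of degree $j-9m$ on one of them. Thus $j\ge9m$. $\square$

**Proof of Theorem A.** Let $s\in H^0(\overline{\mathcal M}_{g,k},\omega^{\otimes m})$, and let $v$ be a divisorial valuation. It has a centre because $\overline M_g$ is proper. Use the notation of §3.

If $P\ne1$, Propositions 5.1 and 3.1(c) give $A(v)\ge1$. If $P=1$, Lemma 5.2 and Proposition 3.1(a), (b) give $A(v)\ge1$, unless the centre lies on $\Delta_1$ and $|G|\le6$.

In that remaining case $A(v)\ge0$, because $\delta=0$. A local equation $t\in R$ of $\Delta_1$ has $w(t)\ge1/6$. By Lemma 5.3,
$$s\in t^{9m}(\det M)^{\otimes m}\subset(\pi\det\Lambda)^{\otimes m}.$$
Thus $s$ is regular at $v$ in every case.

Conversely, in any characteristic, a form regular at every divisorial valuation is regular in codimension one on each étale chart of the stack. It is therefore a section of $\omega^{\otimes m}$. This proves the equality in Theorem A. It also gives $P_m(\overline M_{g,\mathbb C})\le h^0(\overline{\mathcal M}_{g,\mathbb C},\omega^{\otimes m})$.

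The stack $\overline{\mathcal M}_g$ is smooth and proper over $\mathbb Z$. So $H^0(\overline{\mathcal M}_{g,\mathbb Z},\omega^{\otimes m})$ is a finitely generated free abelian group, and its reduction modulo $p$ injects into the space of sections in characteristic $p$. Therefore
$$h^0(\overline{\mathcal M}_{g,\mathbb C},\omega^{\otimes m})\le h^0(\overline{\mathcal M}_{g,k},\omega^{\otimes m}),$$
which proves the inequality. General type for $g\ge22$ now follows from [HM, Ha, EH, FJP].

Finally, suppose there were a dominant, generically finite, separable map $Y\times\mathbb P^1\dashrightarrow\overline M_g$. A nonzero everywhere regular pluricanonical form would pull back to another such form. This is impossible, since the canonical bundle has negative degree on a general fibre $\mathbb P^1$. $\square$

**Proof of Theorem B.** Apply Theorem C to the stack of smooth curves. Condition 1 is Lemma 5.2. Condition 2 is Proposition 4.3 when $p\ge13$ and $g\ge7$, and Proposition 4.4 for arbitrary $p$ when $g\ge h_0$. $\square$
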